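\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\cE{\mathcal{E}}
\def\cU{\mathcal{U}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\supp{supp}

\begin{document}

\title{Steady 3d Euler flows via energy-decreasing isotopies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_0$ be a smooth solenoidal field on $\TT^3$ or on a bounded domain which is not a steady Euler flow. We show that $B_0$ can be deformed by a smooth volume-preserving isotopy, with strictly decreasing energy, so that it converges strongly in $L^2$ to a weak steady Euler flow. This gives the topologically accessible equilibria predicted by Moffatt in 1985. If monotonicity is not required, the energy of the limit can be any number above the infimum in Arnold's variational problem. For an open and dense set of fields on $\TT^3$, the limit is H\"older continuous and its flow is conjugate to that of $B_0$. The proof combines convex integration with a descent argument that produces Reynolds stresses which are arbitrarily small in $L^1$.
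\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stationary Euler equations in three dimensions,
\begin{equation}\label{Euler}
v\cdot\nabla v+\nabla p=0\,,\qquad \Div v=0\,,
\end{equation}
describe both the steady motions of an ideal fluid and, if $v$ is read as a magnetic field, the equilibria of a perfectly conducting plasma. The second reading suggests a way of solving them. In a perfect conductor the field $B$ is carried by volume-preserving diffeomorphisms, so its topology cannot change, while viscosity drains its energy
\[
E(B):=\int|B|^2\,dx\,.
\]
Arnold~\cite{Ar,AK} formulated the problem of minimizing $E$ among the fields diffeomorphic to a given $B_0$, whose critical points solve~\eqref{Euler}. Moffatt~\cite{Mo} argued that every smooth solenoidal field should relax, with decreasing energy, to an equilibrium. He called this equilibrium \emph{topologically accessible} from $B_0$, and expected it to contain tangential discontinuities in general.

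The obstacle to a proof is a lack of compactness. A relaxing field is only known to be bounded in $L^2$, and there is no evident reason for its weak limits to solve~\eqref{Euler}; see~\cite{Ko}. Nor can one expect a smooth limit, because many fields are not diffeomorphic to any smooth equilibrium~\cite{CV,EP}. For the relaxation equations studied in~\cite{Br,BFV}, convergence is known near some special equilibria~\cite{BFV,MN}. The Voigt regularization of~\cite{CP} produces equilibria from general data, but does not preserve the topology. The stable manifold construction of~\cite{CL} prescribes the final state instead of the initial one. The recent counterexamples to Grad's conjecture~\cite{GLT,La} are smooth, but have very particular topologies.

The closest earlier result is due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. They proved that every smooth solenoidal field on $\TT^3$ is conjugate to a H\"older continuous steady Euler flow. As they point out, this falls short of Moffatt's prediction because the energy does not decrease along their construction. Indeed, their scheme starts from a Reynolds stress of size $|B_0|^2$ and cancels it by adding oscillations with energy of that order.

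Our objective is to prove that every smooth field has accessible equilibria that are reached with decreasing energy, and to determine their energies up to an endpoint.

\subsection{Main results}

Throughout, $M$ is either $\TT^3=(\RR/\ZZ)^3$ or a bounded domain of $\RR^3$. A \emph{field} is a smooth solenoidal vector field in $L^2(M)$. A vector field $v\in L^2(M)$ is a \emph{weak steady Euler flow} if $\Div v=0$ in the sense of distributions and $\int v\otimes v:\nabla u=0$ for all solenoidal $u\in C_c^\infty(M)$.

An \emph{isotopy} is a smooth family $\Phi_t$ of volume-preserving diffeomorphisms of $M$, with $\Phi_0=\Id$, which on each compact time interval is the identity outside a compact subset of $M$. It deforms a field $B_0$ into
\[
B_t:=(\Phi_t)_*B_0=(D\Phi_t\,B_0)\circ\Phi_t^{-1}\,.
\]
Thus $B_t$ solves the ideal induction equation with the velocity $u=\partial_t\Phi_t\circ\Phi_t^{-1}$. We impose no boundary condition on $B_0$, so both conducting walls and line-tied fields are covered.

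Two thresholds are attached to $B_0$. The first, $\cE_*$, is the infimum of $E(B_1)$ over all isotopies. The second, $\cE_\downarrow\geq\cE_*$, is the infimum over the isotopies for which $E(B_t)$ is strictly decreasing on $[0,1]$. We set $\cE_\downarrow:=E(B_0)$ if there are none.

\begin{theorem}\label{T1}
Let $B_0\not\equiv0$ be a field on $M$ and let $\cE>\cE_*$. There is an isotopy $(\Phi_t)_{t\geq0}$ such that:
\begin{enumerate}
\item As $t\to\infty$, $B_t$ converges strongly in $L^2(M)$ to a weak steady Euler flow $v$ with $E(v)=\cE$.
\item If $\cE_\downarrow<\cE<E(B_0)$, the function $t\mapsto E(B_t)$ is strictly decreasing.
\end{enumerate}
Moreover, $\cE_\downarrow<E(B_0)$ unless $B_0$ is itself a steady Euler flow.
\end{theorem}

Both ranges of energies are optimal except possibly for the lower endpoint, since no strong limit has energy below $\cE_*$, or below $\cE_\downarrow$ in the monotone case. Taking $\cE=\cE_*+\varepsilon$, we obtain an exact equilibrium from which no isotopy can extract more than an amount $\varepsilon$ of energy. The field $B_0$ may vanish on open sets, so the theorem applies to knotted and linked flux tubes. By slowing down time one can also make the total dissipation $\int_0^\infty\norm{\nabla u}_{L^2}^2\,dt$ finite.

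For generic fields on the torus, the limit is continuous and keeps the whole orbit structure of $B_0$. By a \emph{flow} of a continuous vector field $v$ we mean a continuous one-parameter group of volume-preserving homeomorphisms whose orbits solve $\dot x=v(x)$.

\begin{theorem}\label{T2}
Let $M=\TT^3$ and assume that $B_0$ has finitely many zeros. Denote its flow by $X^0_t$. Fix $\tau\in(2^{-1/2},1)$ and set $\alpha:=10^{-7}(1-\tau)$. The isotopy of Theorem~\ref{T1} can be chosen so that, in addition:
\begin{enumerate}
\item $B_t\to v$ in $C^\alpha$ and $\Phi_t^{\pm1}\to\Phi^{\pm1}$ in $C^\tau$, where $\Phi$ is a volume-preserving homeomorphism.
\item $X_t:=\Phi\circ X_t^0\circ\Phi^{-1}$ is a flow of $v$, and it is the only one of class $L^\infty_{\rm loc}(\RR,C^{1/2})$.
\item $\{v=0\}=\Phi(\{B_0=0\})$.
\end{enumerate}
\end{theorem}

The hypothesis holds for all fields with only nondegenerate zeros, and these form an open and dense set by Sard's theorem. For such fields, the topology does not force tangential discontinuities at any energy above $\cE_*$.

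Let us state what is not claimed. The velocity $u$ is constructed and does not obey a constitutive law, so the theorems concern accessibility and not the long-time behavior of viscous MHD. We do not assert that $\cE_*$ is attained, or that the limit in Theorem~\ref{T1} is conjugate to $B_0$ when the zero set is infinite. The exponent $\alpha$ has not been optimized.

\subsection{Strategy of the proof and overview of existing results}

Convex integration, in the form introduced by De Lellis and Sz\'ekelyhidi~\cite{DS}, turns a Reynolds stress into oscillations. It was first applied to steady flows in~\cite{CS}. To use it for relaxation, one has to face three difficulties:
\begin{enumerate}
\item It adds an energy comparable to the $L^1$ norm of the stress. Smallness of the force in a negative Sobolev norm, which is what relaxation equations provide, does not control this norm.
\item A small deformation cannot create stress where the field vanishes.
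\item The energy goes up at each step of the iteration.
\end{enumerate}

The key point is the first one. We measure the length of an isotopy by the time integral of the $L^\infty$ norm of its strain. With this choice, paths of finite length converge strongly, so a descent in the spirit of Ekeland's principle~\cite{Ek} reaches fields where the slope of $E$ is arbitrarily small. By duality, this slope is the least mass of a stress that balances the force. The same duality underlies the theory of Michell trusses~\cite{BGS}.

For the second difficulty, we approximate the stress by finitely many bars under tension, and pull a thin filament of field along each bar. This costs almost no energy because curves have zero capacity in $\RR^3$. Similar ``tentacles'', without the volume constraint, appear in~\cite{BHM}. For the third, we store energy in small twists of the field while it descends, and release it while the iteration runs.

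Our convex integration step borrows two ideas from~\cite{EPP}: the wave vector is almost, but not exactly, orthogonal to the field, and the zeros are approached gradually. We generate the diffeomorphisms as flows of solenoidal fields, as is done for time-dependent MHD in~\cite{GS}, and we give neighboring waves disjoint supports, as for Mikado flows~\cite{DaS}.

The paper is organized as follows. Section~\ref{S2} states the four propositions behind the theorems. They are proved in Sections~\ref{S3}--\ref{S5}. Theorems~\ref{T1} and~\ref{T2} are proved in Sections~\ref{S6} and~\ref{S7}. An appendix collects some auxiliary results.

\section{Overview of the relaxation scheme}\label{S2}

\subsection{The slope of the energy}

We write $\norm{\cdot}_k$ for the $C^k$ norm, $|\cdot|$ for the operator norm of a matrix and $Su$ for the symmetric part of $\nabla u$. Isotopies are concatenated after an increasing change of time that is flat at the junctions. This preserves smoothness and strict monotonicity of the energy.

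A \emph{stress} is a finite measure on $M$ with values in the symmetric matrices. Let
\[
\cU:=\Big\{u\in C_c^\infty(M,\RR^3):\ \Div u=0,\ \textstyle\int u=0,\ |Su|\leq1\Big\}\,,
\]
and define
\[
\norm{T}_*:=\sup_{u\in\cU}\int T:\nabla u\,,\qquad \sigma(B):=\norm{B\otimes B}_*\,.
\]
On a bounded domain the condition $\int u=0$ is automatic. Since $\norm T_*\leq3\int|T|$, the function $\sigma$ is continuous on $L^2$. A solenoidal $v\in L^2$ is a weak steady Euler flow if and only if $\sigma(v)=0$.

A \emph{null stress} is a smooth, compactly supported, divergence-free stress with zero integral. The seminorm $\norm\cdot_*$ vanishes on null stresses and on stresses of the form $f\Id$. Finally, along an isotopy with velocity $u$,
\begin{equation}\label{dE}
\frac{d}{dt}E(B_t)=2\int B_t\otimes B_t:\nabla u\,.
\end{equation}

\subsection{The four steps}

The first two propositions provide a starting point with a small Reynolds stress.

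\begin{proposition}\label{Pdescent}
Let $B$ be a field and $\varepsilon>0$. Either $\sigma(B)\leq2\varepsilon$, or an isotopy with strictly decreasing energy takes $B$ to a field $B'$ with $\sigma(B')\leq2\varepsilon$.
\end{proposition}

\begin{proposition}\label{Pstress}
Let $B$ be a field and $\eta>0$.
\begin{enumerate}
\item There is a stress $R\in C_c^\infty(M)$ with $\norm R_{L^1}\leq\sigma(B)$ and $\norm{B\otimes B+R}_*\leq\eta$.
\item If $M=\TT^3$ and $B$ has finitely many zeros, there are a smooth stress $R$ and a constant $A$ such that
\[
\norm R_{L^1}\leq2\sigma(B)+\eta\,,\qquad \norm{B\otimes B+R}_*=0\,,\qquad |R|\leq A|B|^2\,.
\]
\end{enumerate}
\end{proposition}

The third adds a rank-one stress to $v\otimes v$ by means of an isotopy. Let $\zeta_1,\dots,\zeta_9$ be the vectors $e_1,e_2,e_3$ and $(e_i\pm e_j)/\sqrt2$ with $i<j$, in this order. We set $P:=1000$.

\begin{proposition}\label{Pstep}
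There is an absolute constant $C_1$, and for each $\kappa\in(0,1)$ there are constants $C_\kappa,K_\kappa$, with the following property. Let $K\geq K_\kappa$, $\Lambda\geq1$ and $\zeta\in\{\zeta_1,\dots,\zeta_9\}$. Let $v$ be a field and $\rho\geq0$ a compactly supported Lipschitz function. Assume that the $\Lambda^{-1}$-neighborhood $U$ of $\supp\rho$ has its closure in $M$, and that
\[
K^{-1}\leq|v|\leq K\,,\qquad \rho\leq K\,,\qquad |\nabla v|,|\nabla\rho|\leq\Lambda\qquad\text{on }U\,.
\]
Then there is an isotopy $(\phi_s)_{s\in[0,1]}$ supported in $U$ such that $v_s:=(\phi_s)_*v$ satisfies
\begin{equation}\label{stepid}
v_s\otimes v_s=v\otimes v+s^2\rho\,\zeta\otimes\zeta+T_s+F_s\,,\qquad |F_s|\leq K^{-1}\,.
\end{equation}
Here $T_s$ is a null stress, $F_s$ is Lipschitz, and both are supported in $U$. Furthermore, on $U$,
\begin{gather}
|v_s-v|\leq C_\kappa\sqrt\rho+K^{-1}\,,\qquad |v_s|\geq|v|-C_1\kappa\sqrt\rho-K^{-1}\,,\label{stepC0}\\
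|\phi_s^{\pm1}-\Id|\leq\Lambda^{-1}\,,\qquad |D\phi_s^{\pm1}|\leq K^P\,,\qquad |\nabla v_s|,|\nabla F_s|\leq K^P\Lambda\,.\label{stepC1}
\end{gather}
\end{proposition}

Integrating the trace of~\eqref{stepid} gives
\begin{equation}\label{stepE}
\Big|E(v_s)-E(v)-s^2\int\rho\Big|\leq3|M|K^{-1}\,.
\end{equation}
The last proposition restores monotonicity.

\begin{proposition}\label{Pmono}
Let $(\Phi_t)_{t\geq0}$ be an isotopy such that $B_t\to v$ in $L^2$, with $\cE:=E(v)<E(B_0)$. Suppose that $E(B_t)$ is strictly decreasing on $[0,t_1]$ and that $E(B_t)<\cE$ for $t\geq t_1$. Then there is another isotopy along which $B_0$ converges to $v$ in $L^2$ with strictly decreasing energy.
\end{proposition}

\section{Construction of the initial subsolution}\label{S3}

\begin{proof}[Proof of Proposition~\ref{Pdescent}]
A \emph{move} is the flow of some $u\in\cU$ over a time interval on which $dE/dt\leq-\varepsilon$. Put $B^0:=B$. If no move starts at $B^n$, then $\sigma(B^n)\leq\varepsilon/2$ by~\eqref{dE}, and we are done. Otherwise, perform a move whose duration $h_n$ is at least half the supremum of the possible durations, and call the result $B^{n+1}$.

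Suppose that the process never stops. Then $h_*:=\sum h_n\leq E(B)/\varepsilon$. Let $\phi_t$, $0\leq t<h_*$, be the concatenation of the moves, without change of time. It is extended by the identity if $M$ is a domain. Since $|Su|\leq1$, we have $|D\phi_t^{\pm1}|\leq\exp h_*$. Lemma~\ref{Lcompact} then gives
\[
\norm{\partial_t\phi_t}_0\leq C\,,\qquad \norm{\partial_tD\phi_t}_{L^2}=\norm{(\nabla u\circ\phi_t)D\phi_t}_{L^2}\leq C\exp h_*\,.
\]
Hence $\phi_t$ and $\phi_t^{-1}$ converge uniformly as $t\to h_*$, and $D\phi_t$ converges in $L^2$ while staying bounded. By dominated convergence, $D\phi_t\,B$ converges in $L^2$. Composition with the volume-preserving maps $\phi_t^{-1}$ retains this convergence, as one sees by approximating the limit by continuous functions. Therefore $B^n\to B^\infty$ strongly in $L^2$.

We claim that $\sigma(B^\infty)\leq\varepsilon$. If not, some $u\in\cU$ satisfies $\int B^\infty\otimes B^\infty:\nabla u<-\varepsilon$. Let $Z_t$ be the flow of $u$. The quantity
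\[
\frac{d}{dt}E((Z_t)_*W)=2\int(DZ_t\,W)\otimes(DZ_t\,W):(\nabla u\circ Z_t)
\]
is continuous in $(t,W)\in\RR\times L^2$. So there is $h>0$ such that, for all large $n$, flowing $B^n$ along $u$ for time $h$ is a move. This contradicts $h_n\to0$. By continuity, $\sigma(B^n)\leq2\varepsilon$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pstress}]
On the span of $\{Su:u\in\cU\}$, with the supremum norm, the functional $Su\mapsto-\int B\otimes B:Su$ has norm $\sigma(B)$. By the Hahn--Banach and Riesz theorems, there is a stress $\mu$ with $\int|\mu|\leq\sigma(B)$ such that $T:=B\otimes B+\mu$ satisfies $\norm T_*=0$. We denote mollification with an even kernel by a subscript $\varepsilon$.

(1) Take $\chi\in C_c^\infty(M,[0,1])$ such that $(1-\chi)T$ and $(1-\chi)B\otimes B$ have small mass, and set $R:=(\chi\mu)_\varepsilon$. Then $\norm R_{L^1}\leq\sigma(B)$ and
\[
B\otimes B+R=T-(1-\chi)T+\big[(\chi T)_\varepsilon-\chi T\big]+\big[B\otimes B-(\chi B\otimes B)_\varepsilon\big]\,.
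\]
The last bracket is small in $L^1$ for small $\varepsilon$. So it suffices to show that the first bracket tends to zero in $\norm\cdot_*$.

For $u\in\cU$, Lemma~\ref{Lcompact} gives $u_\varepsilon-u=\curl a$ with $\norm a_1\leq C\varepsilon^{1/2}$ on $M$. The field $\curl(\chi a)$ is a multiple of an element of $\cU$, so $\int T:\nabla\curl(\chi a)=0$. Hence
\[
\int\big[(\chi T)_\varepsilon-\chi T\big]:\nabla u=\int T:\big[\chi\nabla\curl a-\nabla\curl(\chi a)\big]=O\Big(\varepsilon^{1/2}\norm\chi_2\int|T|\Big)\,,
\]
uniformly in $u$.

(2) On $\TT^3$ we have $\norm{T_\varepsilon}_*=0$, so $T':=T_\varepsilon+p\Id$ is divergence-free for some smooth $p$. Near each zero $x_0$ of $B$, write $T'=\mathcal DG$ as in Lemma~\ref{LBeltrami}. Since $\mathcal D$ annihilates affine functions, we may assume that $G=O(|x-x_0|^2)$.

Let $\chi_r$ be a standard cutoff of the ball of radius $r$ around $x_0$, equal to $1$ near $x_0$. Then $\mathcal D(\chi_rG)$ is bounded uniformly in $r$. Subtracting these terms from $T'$, one for each zero, we get a divergence-free stress $T''$ that vanishes near the zeros of $B$.

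Let $R$ be the traceless part of $T''-B\otimes B$. Then $\norm{B\otimes B+R}_*=0$. Near the zeros $|R|\leq2|B|^2$, so $|R|\leq A|B|^2$ everywhere for some $A$. Outside the balls, $R$ is the traceless part of $T_\varepsilon-B\otimes B$. Thus
\[
\norm R_{L^1}\leq2\sigma(B)+2\norm{(B\otimes B)_\varepsilon-B\otimes B}_{L^1}+C(\varepsilon)r^3\,.
\]
We choose first $\varepsilon$ and then $r$ small.
\end{proof}

\section{Construction of the diffeomorphisms and estimates}\label{S4}

Fix a smooth $1$-periodic function $\psi$ with
\[
\int_0^1\psi=0\,,\qquad\int_0^1\psi^2=1\,,\qquad\psi\geq-\kappa\,.
\]
For instance, take $\psi=\kappa(g-1)$, where $g\geq0$ has mean $1$ and mean square $1+\kappa^{-2}$. The one-sided bound will prevent the creation of new zeros. In this section, constants may depend on $\kappa$ unless they are called absolute.

\subsection{The building block}

\begin{lemma}\label{Lblock}
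Let $H$ be large and $N:=H^7$. Let $\bar v\in\RR^3$, a unit vector $\xi$ and $a\in C_c^\infty(\RR^3)$ satisfy
\[
|\bar v|\leq H\,,\qquad|\bar v\times\xi|\geq H^{-1}\,,\qquad\norm a_3\leq H\,.
\]
Then there are a linear function $\theta$, an isotopy $\phi_s$ and null stresses $T_s$, $s\in[0,1]$, the last two supported in $\supp a$, such that $w:=s\,a\,\psi(\theta)\,\xi$ satisfies
\begin{gather}
\norm{(\phi_s)_*\bar v-\bar v-w}_0\leq H^{-1}\,,\label{block1}\\
\norm{\bar v\otimes w+w\otimes\bar v+w\otimes w-s^2a^2\xi\otimes\xi-T_s}_0\leq H^{-1}\,,\label{block2}\\
\norm{D\phi_s^{\pm1}}_0\leq N^2\,,\qquad\norm{D^2\phi_s}_0+\norm{\nabla T_s}_0\leq N^4\,.\label{block3}
\end{gather}
\end{lemma}

\begin{proof}
Choose orthonormal coordinates with $\xi=e_1$ and $\bar v=(\bar v_1,m,0)$, where $m=|\bar v\times\xi|$. Let $\psi_2$ be periodic with $\psi_2''=\psi$, and put
\[
\theta:=Nx_2+N^2x_3\,,\qquad h:=\frac{a\,\psi_2(\theta)}{mN^3}\,.
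\]
We define $\phi_s$ as the flow of the solenoidal field $(\partial_3h,0,-\partial_1h)$.

In the variables $y=Lx$, with $L:=\operatorname{diag}(1,N,N^2)$, we have $\theta=y_2+y_3$, and this field becomes
\[
Y=\frac1{mN}\Big(a\,\psi_2'(\theta)+N^{-2}\partial_3a\,\psi_2(\theta),\ 0,\ -\partial_1a\,\psi_2(\theta)\Big)\,.
\]
Here $\partial_ia$ still denotes derivatives in $x$. The $C^2$ norm of $Y$ in the variables $y$ is at most $\delta:=CH^2/N$. Its flow $\widetilde\phi_s=L\phi_sL^{-1}$ therefore satisfies
\[
\norm{\widetilde\phi_s^{\pm1}-\Id}_2\leq C\delta\,,\qquad D\widetilde\phi_s\circ\widetilde\phi_s^{-1}=\Id+s\,D_yY+O(\delta^2)\,.
\]
The first bound gives the estimates for $\phi_s$ in~\eqref{block3}.

We apply the second formula to $V:=L\bar v=(\bar v_1,Nm,0)$. Note that $|V|\delta^2\leq CH^{-2}$, that $\bar v_1\partial_{y_1}Y=O(H^{-4})$, and that
\[
Nm\,\partial_{y_2}Y=\big(a\,\psi(\theta)+O(H/N),\ 0,\ O(H)\big)\,.
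\]
Returning to the variables $x$ divides the third component by $N^2$. Hence $(\phi_s)_*\bar v=\bar v+w+O(H^{-2})$, which proves~\eqref{block1}.

The stress to be approximated in~\eqref{block2} is
\[
s\,a\,\psi(\theta)(\bar v\otimes\xi+\xi\otimes\bar v)+s^2a^2(\psi^2-1)(\theta)\,\xi\otimes\xi\,.
\]
Both profiles have zero mean and both matrices annihilate $e_3$. Lemma~\ref{LAiry}, with $\nu=e_3$ and $k=(0,N,N^2)$, gives $T_s$ with an error $O(H^2/N)$ and with $\nabla T_s=O(H^2N^2)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Pstep}}

Set $H:=K^{10}$, $N:=H^7$ and $n:=\lceil K^3\rceil$. Let $\ell^{-1}$ be an even integer in $[\Lambda N^3,2\Lambda N^3]$. Fix a nonnegative $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{j\in\ZZ^3}\chi(x-j)^2=1$, and write $\chi_j(x):=\chi(x/\ell-j)$. Fix also eight smooth $1$-periodic functions $g_c\geq0$, indexed by $c\in(\ZZ/2)^3$, with disjoint supports and mean square $1$. Some coordinate vector $\nu$ is orthogonal to $\zeta$.

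For the indices $j$ with $\rho_j:=\rho(\ell j)>0$, define
\[
a_j(x):=\sqrt{\rho_j}\,\chi_j(x)\,g_{[j]}(n\,\nu\cdot x/\ell)\,,\qquad\bar v_j:=v(\ell j)\,,
\]
where $[j]$ is the class of $j$ modulo $2$. The supports of the $a_j$ lie in $U$. They are pairwise disjoint: $\chi_j$ separates indices in the same class, and $g_{[j]}$ separates different classes. On $\supp\chi_j$ we have $|v-\bar v_j|+|\rho-\rho_j|\leq CN^{-3}$.

Apply Lemma~\ref{LAiry} in the variables $x/\ell-j$, with $k=n\nu$, to the stresses $\rho_j\chi_j^2(g_{[j]}^2-1)\zeta\otimes\zeta$. At most eight of them overlap, so
\begin{equation}\label{slabs}
\sum_ja_j^2\,\zeta\otimes\zeta=\rho\,\zeta\otimes\zeta+T'+O(K^{-2})\,,
\end{equation}
where $T'$ is a null stress with $|\nabla T'|\leq CKn/\ell$.

Rotating $\zeta$ by an angle at most $K^{-3}$, and changing its sign if necessary, we find unit vectors $\xi_j$ with
\begin{equation}\label{tilt}
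|\xi_j\otimes\xi_j-\zeta\otimes\zeta|\leq CK^{-3}\,,\qquad|\bar v_j\times\xi_j|\geq\tfrac12K^{-4}\,,\qquad\bar v_j\cdot\xi_j\geq0\,.
\end{equation}
In the variables $x/\ell-j$, the $C^3$ norm of $a_j$ is at most $CK^{1/2}n^3\leq H$. So Lemma~\ref{Lblock} applies to $(\bar v_j,\xi_j,a_j)$ in these variables. We scale back and glue the resulting isotopies, whose supports are disjoint, to obtain $\phi_s$. The bounds for $\phi_s$ in~\eqref{stepC1} follow from~\eqref{block3} and the size of the supports.

Let $w_j=s\,a_j\psi(\theta_j)\xi_j$ be the corresponding waves. On $\supp a_j$ we have $|(\phi_s)_*(v-\bar v_j)|\leq CN^2N^{-3}$. Thus~\eqref{block1} gives, on this set,
\begin{equation}\label{vs}
v_s=\bar v_j+w_j+O(K^{-10})=v+w_j+O(K^{-10})\,.
\end{equation}
Elsewhere $v_s=v$. Since $\bar v_j\cdot\xi_j\geq0$ and $\psi\geq-\kappa$, we have $|\bar v_j+w_j|\geq|\bar v_j|-\kappa a_j$. Moreover, $a_j\leq C_1\sqrt\rho+CN^{-3/2}$ with $C_1$ absolute. This proves~\eqref{stepC0}.

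By~\eqref{vs},
\[
v_s\otimes v_s-v\otimes v=\sum_j(\bar v_j\otimes w_j+w_j\otimes\bar v_j+w_j\otimes w_j)+O(K^{-9})\,.
\]
Let $T_s$ be the sum of $s^2T'$ and the null stresses of the blocks, and define $F_s$ by~\eqref{stepid}. Then~\eqref{block2}, \eqref{tilt} and~\eqref{slabs} give $|F_s|\leq CK^{-2}\leq K^{-1}$.

Finally, the chain rule and~\eqref{block3} yield
\[
|\nabla v_s|\leq C(N^4\ell^{-1}K+N^2\Lambda)N^2\leq CKN^9\Lambda\,,\qquad|\nabla T_s|\leq CN^4\ell^{-1}\,.
\]
Therefore $|\nabla F_s|\leq CK^2N^9\Lambda=CK^{632}\Lambda$, which completes the proof of~\eqref{stepC1}.\qed

\section{Proof of Proposition~\ref{Pmono}}\label{S5}

\subsection{Twists}
Let $D\Subset M$ be a small ball, and let $(r,\theta,z)$ be cylindrical coordinates around an axis through its center. Let $f(r,z)\not\equiv0$ be smooth and compactly supported in $D\cap\{r>0\}$. The twist
\[
\Psi_s(r,\theta,z):=(r,\theta+sf(r,z),z)
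\]
preserves volume. In the orthonormal cylindrical frames, $D\Psi_s$ adds $s\,r\,B\cdot\nabla f$ to the component $B_\theta$ and keeps the other two. Hence
\begin{equation}\label{twist}
E((\Psi_s)_*B)=E(B)+2s\int rB_\theta\,B\cdot\nabla f+s^2\int r^2(B\cdot\nabla f)^2\,.
\end{equation}
If $B_z>0$ on $\overline D$, the last integral is positive. Otherwise $f$ would be constant along the integral curves of $B$, all of which leave $D$.

\subsection{Choice of the amplitude}
Write $\bar e(t):=E(B_t)$. Choose $0<t_0<t_0'<t_1$ such that $\bar e>\cE$ and $\bar e'<0$ on $[t_0,t_0']$.

No $B_t$ vanishes identically. So we can cover $[t_0,\infty)$ by a locally finite family of bounded open intervals $I_j$, and choose balls $D_j$ with axes such that $(B_t)_z>0$ on $\overline{D_j}$ for $t\in I_j$. Passing to smaller balls, we ensure that $|D_j|\to0$ and that $D_j\cap D_k=\emptyset$ whenever $j\neq k$ and $I_j\cap I_k\neq\emptyset$.

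Take functions $f_j$ as above and a partition of unity $\omega_j(t)$ subordinate to the $I_j$. Let $\Psi_{t,s}$ be the product of the twists with angles $s\,\omega_j(t)f_j$, whose supports are disjoint. By~\eqref{twist},
\[
E((\Psi_{t,s})_*B_t)=\bar e(t)+2sL(t)+s^2Q(t)\,,
\]
with $L$ and $Q$ smooth and $Q>0$. Changing the sign of all the $f_j$ if necessary, we may assume that $L(t_0')\geq0$.

For $t\leq t_0'$, let $s(t)$ be a small multiple of a smooth function that vanishes for $t\leq t_0$ and is positive afterwards. Then $e(t):=\bar e+2sL+s^2Q$ has negative derivative on $[t_0,t_0']$, and $e(t_0')>\bar e(t_0')$.

The function $\max\{\bar e,\cE\}$ is nonincreasing and eventually equals $\cE$. Hence $e(t)$ extends to a smooth, strictly decreasing function that exceeds $\max\{\bar e,\cE\}$ on $[t_0',\infty)$. We can make it tend to $\cE$ as fast as we wish. For $t\geq t_0'$, let $s(t)$ be the unique positive root of
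\begin{equation}\label{quad}
2sL(t)+s^2Q(t)=e(t)-\bar e(t)\,.
\end{equation}
The function $s$ is smooth, and the energy along the isotopy $\Psi_{t,s(t)}\circ\Phi_t$ is strictly decreasing.

It remains to check convergence. If two fields $B$ and $B'$ agree outside a set $V$, then $\norm{B'}_{L^2(V)}^2=\norm B_{L^2(V)}^2+E(B')-E(B)$, so
\begin{equation}\label{smallset}
\norm{B'-B}_{L^2}\leq2\norm B_{L^2(V)}+\big(E(B')-E(B)\big)_+^{1/2}\,.
\end{equation}
We apply this to $B_t$ and its twist. The measure of $V$ tends to zero, $B_t$ converges in $L^2$, and $e(t)-\bar e(t)\to0$. Thus the new fields also converge to $v$.\qed

\section{Proof of Theorem~\ref{T1}}\label{S6}

\subsection{Pulling the field along a segment}
All segments are closed, contained in $M$, and of length less than $1/4$.

\begin{lemma}\label{Lfinger}
Let $B$ be a field that does not vanish at one endpoint of a segment $J$, and let $\eta>0$. There is an isotopy $\phi_s$, supported in a compact set of measure at most $\eta$, such that $\norm{(\phi_s)_*B-B}_{L^2}\leq\eta$ for $s\in[0,1]$ and $(\phi_1)_*B$ has no zeros on $J$.
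\end{lemma}

\begin{proof}
Use coordinates $(y,z)\in\RR^2\times\RR$ with $J=\{0\}\times[0,l]$. For some small $d>0$, we have $B\neq0$ on $\{0\}\times[0,d]$ and $\{0\}\times[0,l+d]\subset M$. Let $g(z)$ be smooth, positive on $(0,l+d)$ and zero elsewhere. After multiplying $g$ by a large constant, the time-one map of $\dot z=g(z)$ sends $[0,d]$ onto an interval containing $[0,l]$.

Put $\varrho:=\log|y|$ and $h(\varrho):=b(-\varrho/n)$. Here $n$ is large, and $b$ is a fixed smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The vector field
\[
u:=\Big(-\tfrac12g'(z)h(\varrho)\,y,\ g(z)\big(h(\varrho)+\tfrac12h'(\varrho)\big)\Big)
\]
is smooth, solenoidal and supported in $V:=\{\varrho\leq-n,\ 0\leq z\leq l+d\}$. On the axis it equals $(0,g)$. So its flow $\phi_s$ has the last property in the statement.

This flow fixes $y/|y|$, and
\[
\dot\varrho=-\tfrac12g'h\,,\qquad\dot z=g\,(h+\tfrac12h')\,,\qquad h',h''=O(1/n)\,.
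\]
By Gr\"onwall's inequality, $\varrho_s-\varrho$ and the Jacobian matrix of $(\varrho,z)\mapsto(\varrho_s,z_s)$ are bounded uniformly in $n$, and $\partial_\varrho z_s=O(1/n)$. Moreover, $\partial_\varrho z_s=0$ for $\varrho\leq-2n-C$, because $h=1$ along those trajectories. In Euclidean terms, $|D\phi_s|\leq C+|\partial_\varrho z_s|/|y|$. Therefore
\[
\int_V|D\phi_s|^2\leq C|V|+\frac C{n^2}\int_{-2n-C}^{-n}d\varrho\leq\frac Cn\,.
\]
Since $B$ is bounded near $J$, the lemma follows for large $n$.
\end{proof}

\subsection{Adding a truss}
A \emph{bar} is a stress $\beta=m\,\zeta\otimes\zeta\,\mathcal H^1|_J$, where $m>0$, $\zeta$ is one of the $\zeta_i$ and $J$ is a segment parallel to $\zeta$. We write $|\beta|:=m\,\mathcal H^1(J)$.

\begin{lemma}\label{Lbar}
Let $B\not\equiv0$ be a field, $\beta$ a bar and $\eta>0$. There is an isotopy, supported in a compact set of measure at most $\eta$, that deforms $B$ into fields $B_s$, $s\in[0,1]$, with
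\begin{gather*}
\norm{B_1\otimes B_1-B\otimes B-\beta}_*\leq\eta\,,\\
E(B_s)\leq E(B)+|\beta|+\eta\,,\qquad E(B_1)\geq E(B)+|\beta|-\eta\,.
\end{gather*}
\end{lemma}

\begin{proof}
Join a point where $B\neq0$ to an endpoint of $J$ by a polygonal path in $M$. Apply Lemma~\ref{Lfinger} to its edges in order, and then to $J$. This deforms $B$, through fields arbitrarily close to it in $L^2$, into a field $B'$ with no zeros on $J$.

In the coordinates of the previous proof, let $\rho:=m\,a(z)\,\omega_\varepsilon(y)$. Here $a\in C_c^\infty((0,l),[0,1])$ is close to $1$ in $L^1$, and $\omega_\varepsilon$ is a standard mollifier on $\RR^2$. For $u\in\cU$,
\[
\int\rho\,\zeta\otimes\zeta:\nabla u=-m\int a'(z)\,\omega_\varepsilon(y)\,\zeta\cdot u(y,z)\,dy\,dz\,.
\]
By Lemma~\ref{Lcompact}, this converges to $\int a\beta:\nabla u$ as $\varepsilon\to0$, uniformly in $u$. Hence $\norm{\rho\,\zeta\otimes\zeta-\beta}_*$ and $\int\rho-|\beta|$ can be made arbitrarily small.

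For small $\varepsilon$, the support of $\rho$ has small measure and $B'$ does not vanish on it. We apply Proposition~\ref{Pstep} to $B'$ and $\rho$, with $\kappa=1/2$ and with $K,\Lambda$ large. The conclusion follows from~\eqref{stepid} and~\eqref{stepE}.
\end{proof}

\begin{lemma}\label{Lstage}
Let $B\not\equiv0$ be a field, $d>12\sigma(B)$ and $\eta>0$. There is an isotopy that deforms $B$ into fields $B_s$, $s\in[0,1]$, with
\begin{gather*}
\sigma(B_1)\leq\eta\,,\qquad\norm{B_s-B}_{L^2}\leq2\sqrt d\,,\\
E(B_s)\leq E(B)+d+\eta\,,\qquad E(B_1)\geq E(B)+d-\eta\,.
\end{gather*}
\end{lemma}

\begin{proof}
We may assume that $\eta<d$. Take $R$ from Proposition~\ref{Pstress}(1), with $\norm{B\otimes B+R}_*$ small. Set $\rho_i:=\Gamma_i(R)$, with $\Gamma_i$ as in Lemma~\ref{Lnine}. Then $\sum\int\rho_i<d$. Add the same nonnegative bump function to $\rho_1,\rho_2,\rho_3$ so that $\sum\int\rho_i=d$. The stress $\sum\rho_i\zeta_i\otimes\zeta_i$ differs from $R$ by a multiple of the identity.

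Approximate each $\rho_i$ in $L^1$ by a positive combination of indicator functions of small closed cubes in $M$ with an edge parallel to $\zeta_i$. For such a cube $Q=Q'\times[0,l]$,
\[
\int_Q\zeta_i\otimes\zeta_i:\nabla u=\int_{Q'}\zeta_i\cdot\big(u(y,l)-u(y,0)\big)\,dy\,.
\]
The Riemann sums of the last integral are pairings of $\nabla u$ with sums of bars. By Lemma~\ref{Lcompact}, they converge uniformly on $\cU$. So there are finitely many bars $\beta_k$ for which $\norm{B\otimes B+\sum\beta_k}_*$ and $\sum|\beta_k|-d$ are as small as we wish.

Now apply Lemma~\ref{Lbar} to each bar in turn, with a sufficiently small tolerance. This gives the bounds on $\sigma$ and on $E$. The whole isotopy is supported in a set of arbitrarily small measure, so the bound on $B_s-B$ follows from~\eqref{smallset}.
\end{proof}

\subsection{The iteration}
Since $\cE>\cE_*$, some isotopy takes $B_0$ to a field of energy less than $\cE$. If $\cE>\cE_\downarrow$ and $\cE<E(B_0)$, we choose it with strictly decreasing energy. We continue with Proposition~\ref{Pdescent}, which can only lower the energy, and reach a field $v_0$ with
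\[
d_0:=\cE-E(v_0)>24\,\sigma(v_0)\,.
\]

Suppose that $d_q:=\cE-E(v_q)>24\,\sigma(v_q)$. Lemma~\ref{Lstage}, with $d=d_q/2$ and $\eta=d_q/100$, gives a field $v_{q+1}$ with
\[
0.49\,d_q\leq d_{q+1}\leq0.51\,d_q\,,\qquad24\,\sigma(v_{q+1})<d_{q+1}\,.
\]
The intermediate fields have energy less than $\cE$ and lie within $2\sqrt{d_q}$ of $v_q$ in $L^2$. Since $\sum\sqrt{d_q}<\infty$, the concatenated path converges in $L^2$. Its limit $v$ is solenoidal and satisfies $E(v)=\cE$ and $\sigma(v)=0$. This proves~(1).

If $\cE_\downarrow<\cE<E(B_0)$, the path satisfies the hypotheses of Proposition~\ref{Pmono}, which gives~(2). Finally, if $B_0$ is not steady, then~\eqref{dE} is negative at $t=0$ for some $u\in\cU$. Hence $\cE_\downarrow<E(B_0)$.\qed

\section{Proof of Theorem~\ref{T2}}\label{S7}

We begin with the same descent as in Section~\ref{S6}, and then use Proposition~\ref{Pstress}(2). This gives a field $v_0$, obtained from $B_0$ by an isotopy, and a smooth stress $R$ with
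\begin{equation}\label{init}
\norm{v_0\otimes v_0+R}_*=0\,,\qquad|R|\leq A|v_0|^2\,,\qquad12\norm R_{L^1}<\cE-E(v_0)\,.
\end{equation}

\subsection{Inductive hypotheses}
Set
\[
\gamma:=\frac{20P}{1-\tau}\,,\qquad K_q:=K_0^{2^q}\,,\qquad\Lambda_q:=K_q^\gamma\,,\qquad r_q:=K_q^{-1/8}\,.
\]
We will fix first $\kappa$ and then a large $K_0$. Constants denoted by $C$ do not depend on $q$ or $K_0$.

Define the cutoffs $\vartheta_q:=\min\{1,(|v_0|/r_q-1)_+\}$ for $q\geq0$, and $\vartheta_{-1}:=0$. The set $W_q:=\supp(\vartheta_q-\vartheta_{q-1})$ is contained in $\{|v_0|\geq r_q\}$ and, for $q\geq1$, in $\{|v_0|\leq2r_{q-1}\}$. Each point therefore lies in at most two of the sets $W_q$.

We construct fields $v_q$, joined by isotopies, and Lipschitz stresses $F_q$, with $F_0:=0$. For $q\geq0$ they will satisfy
\begin{equation}\label{H1}
\norm{v_q\otimes v_q+(1-\vartheta_{q-1})R-F_q}_*=0\,,\qquad|\nabla v_q|,|\nabla F_q|\leq\Lambda_q/K_q\,.
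\end{equation}
For $q\geq1$ they will also satisfy
\begin{equation}\label{H2}
\supp F_q\subset\{|v_0|\geq\tfrac12r_{q-1}\}\,,\quad|F_q|\leq9K_{q-1}^{-1}\,,\quad\tfrac12r_{q-1}\leq\cE-E(v_q)\leq2r_{q-1}\,.
\end{equation}
For $q=0$, \eqref{H1} follows from~\eqref{init} if $K_0$ is large.

\subsection{The inductive step}
Fix a smooth $\omega\geq0$, supported in $\{v_0\neq0\}$, with $\int\omega=1/3$. Put
\[
S_q:=(\vartheta_q-\vartheta_{q-1})R-F_q\,,\qquad
\rho_i:=\begin{cases}\Gamma_i(S_q)+h_q\,\omega\,,&i\leq3\,,\\ \Gamma_i(S_q)\,,&i>3\,,\end{cases}
\]
where the constant $h_q$ is determined by
\begin{equation}\label{budget}
\sum_i\int\rho_i=\cE-E(v_q)-r_q\,.
\end{equation}
By~\eqref{init}, $0\leq h_0\leq\cE$. For $q\geq1$ we have $|S_q|\leq Cr_{q-1}^2$ and $r_q=r_{q-1}^2$, so~\eqref{H2} gives $0\leq h_q\leq2r_{q-1}$. Thus the $\rho_i$ are nonnegative, $\Lambda_q$-Lipschitz and supported in $\{|v_0|\geq r_q\}$. Moreover, $\rho_i\leq C$ for $q=0$, and $\rho_i\leq Cr_{q-1}$ for $q\geq1$.

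On $\supp F_q$ we have $|F_q|^{1/2}\leq3r_{q-1}^4\leq6r_{q-1}^3|v_0|$, and $|v_0|$ is bounded below on $\supp\omega$. Consequently, for large $K_0$,
\begin{equation}\label{pointwise}
\sqrt{\rho_i}\leq A'\big(\mathbf 1_{W_q}+2^{-q}\big)|v_0|\,,
\end{equation}
where $A'$ depends only on $A$, $v_0$, $\omega$ and $\cE$. We now fix $\kappa$ so that $36\,C_1\kappa A'\leq1/4$.

Starting from $v_q$, we apply Proposition~\ref{Pstep} nine times. The $i$th application uses
\[
(\zeta,\rho,K,\Lambda)=\big(\zeta_i,\rho_i,K_q,K_q^{(i-1)P}\Lambda_q\big)\,.
\]
Let us check its hypotheses. The gradient bound follows from~\eqref{H1} and~\eqref{stepC1}. The set $U$ lies in $\{|v_0|\geq r_q/2\}$, where $K_q^{-1}\leq2r_q^7|v_0|$. Add up~\eqref{stepC0} over all the applications made so far, and use~\eqref{pointwise} and $\sum_q(\mathbf 1_{W_q}+2^{-q})\leq4$. For large $K_0$, this shows that every field $B$ reached since $v_0$ satisfies
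\begin{equation}\label{lower}
\tfrac12|v_0|\leq|B|\leq C|v_0|\,.
\end{equation}
In particular, $K_q^{-1}\leq|B|\leq K_q$ on $U$, so the next application is allowed.

Let $v_{q+1}$ be the final field and let $F_{q+1}$ be the sum of the nine errors. Since $\sum\rho_i\zeta_i\otimes\zeta_i-S_q$ is a multiple of the identity, \eqref{stepid} gives the first part of~\eqref{H1} for $q+1$. The second part holds because $9K_q^{9P}\Lambda_q\leq\Lambda_{q+1}/K_{q+1}$. By~\eqref{stepE} and~\eqref{budget}, $E(v_{q+1})=\cE-r_q+O(K_q^{-1})$, and~\eqref{H2} follows. For the same reason, all the intermediate fields have energy between $E(v_q)-CK_q^{-1}$ and $\cE-r_q/2$.

\subsection{Convergence}
Let $\bar\Phi_t$ be the concatenated isotopy and $\bar B_t:=(\bar\Phi_t)_*B_0$. We shift time so that $\bar B_q=v_q$. Note that $r_{q-1}^{1/2}=K_q^{-1/32}$ and $\prod_{j\leq q}K_j\leq K_q^2$. For $t\in[q,q+1]$ and $q\geq1$, \eqref{stepC0} and~\eqref{stepC1} give $|\nabla\bar B_t|\leq\Lambda_{q+1}$, together with the following bounds for $(B_t,\Phi_t)=(\bar B_t,\bar\Phi_t)$:
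\begin{equation}\label{final}
\begin{aligned}
\norm{B_t-v_q}_0&\leq CK_q^{-1/32}\,,&\qquad\norm{B_t}_1&\leq CK_q^{8\gamma}\,,\\
\norm{\Phi_t^{\pm1}-\bar\Phi_q^{\pm1}}_0&\leq CK_q^{18P-\gamma}\,,&\norm{D\Phi_t^{\pm1}}_0&\leq CK_q^{18P}\,.
\end{aligned}
\end{equation}
By interpolation,
\[
\norm{B_t-v_q}_{C^\alpha}\leq CK_q^{8\gamma\alpha-(1-\alpha)/32}\,,\qquad\norm{\Phi_t^{\pm1}-\bar\Phi_q^{\pm1}}_{C^\tau}\leq CK_q^{-2P}\,.
\]
The first exponent is negative, because $8\gamma\alpha=0.016$. So the fields converge in $C^\alpha$ to some $v$. The maps and their inverses converge in $C^\tau$ to a volume-preserving homeomorphism $\Phi$ and its inverse.

Both $(1-\vartheta_{q-1})R$ and $F_q$ tend to zero uniformly, so $\sigma(v)=0$. By~\eqref{H2}, $E(v)=\cE$. By~\eqref{lower}, $v$ and $v_0$ have the same zeros. The isotopies of the iteration fix these points, and this proves~(3).

\subsection{Monotonicity}
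Suppose now that $\cE_\downarrow<\cE<E(B_0)$. We repeat the construction of Section~\ref{S5}, with a particular choice of twists for large times.

Since $\bar B_t\to v$ uniformly, there are two disjoint small balls, with axes, in which $(\bar B_t)_z\geq c>0$ for all $t\geq j_0-1$. For $j\geq j_0$, let $I_j:=(j-1,j+1)$, let $D_j$ alternate between the two balls, and take
\[
f_j:=\Lambda_{j+2}^{-1}\,\chi(r,z)\sin(\Lambda_{j+2}z)\,,
\]
with a fixed cutoff $\chi\not\equiv0$ in each ball. Earlier times are covered by finitely many intervals as before, using balls disjoint from these two.

Let $j_0$ be large and $t\in I_j$. The last integral in~\eqref{twist} equals
\[
\int r^2\chi^2\cos^2(\Lambda_{j+2}z)\,(\bar B_t)_z^2+O(\Lambda_{j+2}^{-1})\,,
\]
so it is bounded below by a positive constant. After an integration by parts, the other integral is $O(\Lambda_{j+1}/\Lambda_{j+2})=O(\Lambda_{j+1}^{-1})$.

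Choose $e(t)$ so that $e(t)-\cE\leq r_{q-1}$ on $[q,q+1]$ for large $q$. On this interval $e(t)-\bar e(t)\leq Cr_{q-1}$, so~\eqref{quad} gives $s(t)\leq CK_q^{-1/32}$. The map $\Psi_t:=\Psi_{t,s(t)}$ then satisfies
\[
\norm{\Psi_t^{\pm1}-\Id}_0\leq C\Lambda_{q+2}^{-1}\,,\quad\norm{D\Psi_t^{\pm1}-\Id}_0\leq CK_q^{-1/32}\,,\quad\norm{D^2\Psi_t}_0\leq C\Lambda_{q+3}\,.
\]
Since $\Lambda_{q+3}=K_q^{8\gamma}$ and $|\nabla\bar B_t|\leq\Lambda_{q+1}$, the bounds~\eqref{final} also hold for $\Phi_t:=\Psi_t\circ\bar\Phi_t$ and $B_t:=(\Phi_t)_*B_0$ when $q$ is large. This isotopy has strictly decreasing energy and the same limits $v$ and $\Phi$. Thus~(1) holds in all cases.

\subsection{The flow of $v$}
The flow of $v_q$ is $\bar\Phi_q\circ X^0_t\circ\bar\Phi_q^{-1}$. Passing to the limit in the integral form of the ODE shows that $X_t$ is a flow of $v$. It is of class $C^{\tau^2}\subset C^{1/2}$, locally uniformly in $t$.

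Let $Y_t$ be another flow in $L^\infty_{\rm loc}(\RR,C^{1/2})$ and let $f\in C^\infty(\TT^3)$. Since both flows preserve volume, the function $g:=f\circ X_{-t}-f\circ Y_{-t}$ is a weak solution of
\[
\partial_tg+\Div(vg)=0\,,\qquad g|_{t=0}=0\,.
\]
It belongs to $L^\infty_{\rm loc}(\RR,C^{1/2})$. Mollifying in space as in~\cite{CET}, we obtain
\[
\frac d{dt}\int g_\varepsilon^2=2\int\big((vg)_\varepsilon-v_\varepsilon g_\varepsilon\big)\cdot\nabla g_\varepsilon=O\big(\varepsilon^{\alpha+1/2}\,\varepsilon^{-1/2}\big)\,.
\]
Letting $\varepsilon\to0$ gives $g=0$. As $f$ is arbitrary, $Y_t=X_t$. This proves~(2).\qed

\appendix
\section{Some auxiliary results}

\begin{lemma}\label{Lcompact}
Every $u\in\cU$, extended by zero if $M$ is a domain, satisfies $\norm{\nabla u}_{L^6}+\norm u_{C^{1/2}}\leq C$. Moreover, $u=\curl\mathcal A$, where $\norm{\mathcal A}_{C^{1,1/2}}\leq C$ on a fixed neighborhood of $\overline M$. The constant depends only on $M$.
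\end{lemma}

\begin{proof}
Since $\Delta u=2\Div Su$, the Calder\'on--Zygmund inequality bounds $\nabla u$ in $L^6$. As $u$ has zero mean or is supported in a fixed bounded set, Morrey's inequality bounds it in $C^{1/2}$. Take $\mathcal A:=\curl(-\Delta)^{-1}u$ and apply the Schauder estimates.
\end{proof}

\begin{lemma}\label{Lnine}
There are Lipschitz functions $\Gamma_1,\dots,\Gamma_9\geq0$ on the space of symmetric matrices such that
\[
\sum_i\Gamma_i(S)\,\zeta_i\otimes\zeta_i=S+3|S|\Id\,,\qquad\sum_i\Gamma_i(S)\leq12|S|\,.
\]
\end{lemma}

\begin{proof}
Give $(e_i\pm e_j)/\sqrt2$ the coefficient $2\max\{\pm S_{ij},0\}$. Give $e_i$ the coefficient $S_{ii}+3|S|-\sum_{j\neq i}|S_{ij}|$. The inequality follows by taking traces.
\end{proof}

\begin{lemma}\label{LAiry}
Let $g$ be smooth and $1$-periodic with zero mean, and let $b\in C_c^\infty(\RR^3)$. Let $\nu$ be a unit vector, $\Pi$ a symmetric matrix with $\Pi\nu=0$, and $k\in\RR^3$ with $|k|\geq1$. There is a null stress $T$, supported in $\supp b$, such that
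\begin{align*}
\norm{T-b\,g(k\cdot x)\,\Pi}_0&\leq C_g|\Pi|\,\norm b_2\Big(\frac1{|k|}+\Big|\frac k{|k|}-\nu\Big|\Big)\,,\\
\norm{\nabla T}_0&\leq C_g|\Pi|\,\norm b_3\,|k|\,.
\end{align*}
\end{lemma}

\begin{proof}
By the spectral theorem, $\Pi=\sum_{i=1}^2c_i(\xi_i\times\nu)\otimes(\xi_i\times\nu)$ with $|\xi_i|=1$ and $|c_i|\leq|\Pi|$. Let $g_2$ be periodic with $g_2''=g$, and set
\[
T:=\sum_{i=1}^2c_i\,(\xi_i\times\nabla)\otimes(\xi_i\times\nabla)\big[|k|^{-2}\,b\,g_2(k\cdot x)\big]\,.
\]
This stress has zero integral, and it is divergence-free because $\nabla\cdot(\xi_i\times\nabla)=0$. The estimates follow from the Leibniz rule.
\end{proof}

The last result is the classical representation by Beltrami stress functions; see~\cite{Gu}. Repeated indices are summed.

\begin{lemma}\label{LBeltrami}
For every smooth symmetric $G$, the matrix $(\mathcal DG)_{ij}:=\epsilon_{ikl}\epsilon_{jmn}\partial_k\partial_mG_{ln}$ is symmetric and divergence-free. On a ball, every smooth, symmetric, divergence-free matrix field is of this form.
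\end{lemma}

\end{document}
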